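\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{thmAone}{Theorem A1}
\newtheorem*{thmAtwo}{Theorem A2}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Existence of Magnetic Stars with Arbitrary Field Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take any smooth magnetic field generated by currents inside a spherical gas star. We prove that every sufficiently small multiple of it can be rearranged, without changing the topology of its field lines, into the field of an exact static solution of the non-isentropic Euler--Poisson system with Lorentz force. No symmetry or genericity is assumed. The resulting field is Lipschitz, so it has no current sheets, and it is smooth away from its zeros. The star keeps its mass and its outer layers, and remains stably stratified if it was so. The proof is a convex integration scheme, built on corrugations of the field supported by buoyancy, which converges in $C^\infty$ away from the zeros.
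\end{abstract}
\maketitle

\section{Introduction}

This paper determines which magnetic topologies a gas star in equilibrium can carry. A self-gravitating, perfectly conducting gas obeys
\begin{equation}\label{mhd}
\begin{cases}
\rho_t+\dv(\rho\mathbf v)=0,\qquad s_t+\mathbf v\cdot\nabla s=0,\\
(\rho\mathbf v)_t+\dv(\rho\mathbf v\otimes\mathbf v)+\nabla p=-\rho\nabla\Phi+\frac1{4\pi}(\curl\BB)\times\BB,\\
\BB_t=\curl(\mathbf v\times\BB),\qquad \dv\BB=0,\qquad \Phi=-\rho*|x|^{-1}.
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the specific entropy $s$, the velocity $\mathbf v$ and the magnetic field $\BB$. The pressure is that of an ideal gas, $p=e^s\rho^\gamma$ with $\gamma>1$. A \emph{magnetic star} is a time-independent solution with $\mathbf v=0$ and compactly supported density, so that
\begin{equation}\label{static}
\nabla p=-\rho\nabla\Phi+\frac1{4\pi}(\curl\BB)\times\BB,\qquad \dv\BB=0,\qquad \Phi=-\rho*|x|^{-1}
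\end{equation}
in $\RR^3$. The entropy is recovered from $\rho$ and $p$ where these are positive.

The rigorous study of \eqref{static} was begun by Federbush, Luo and Smoller \cite{FLS}, who treated isentropic stars with an axisymmetric poloidal field by minimization. Jang, Strauss and Wu \cite{JSW} constructed slowly rotating axisymmetric stars with weak fields. Both papers impose a special form on the current. Real stellar currents are complicated and largely unknown, and simulations produce equilibria with no symmetry \cite{Br}. Variable entropy is known to allow more equilibria \cite{Low,Re}. Even so, the field cannot be prescribed freely, because the Lorentz force must restrict to a gradient on each level surface of $\Phi$; see \cite{GL}.

Since \eqref{mhd} freezes the field lines into the gas, the natural thing to prescribe is their topology. The question whether a given topology admits an equilibrium goes back to Parker \cite{Pa}, Arnold \cite{Ar} and Moffatt \cite{Mo}. It has mostly been studied without gravity, that is, for the equation $(\curl\BB)\times\BB=\nabla p$. There, many topologies admit no smooth equilibrium \cite{CV,EP}, and current sheets are expected. The recent smooth non-symmetric equilibria of \cite{GLT,La,EPP2} have nested invariant tori. The closest result to ours is due to Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. They realize every topology by a weak solution of class $C^\alpha$, for a small $\alpha>0$, through a H\"older conjugacy.

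We show that for stars there is no topological obstruction. \emph{Every smooth field generated by currents inside the star is conjugate, by a volume-preserving bi-Lipschitz map and after multiplication by a small constant, to the field of an exact solution of \eqref{static} with bounded current. If the given field has no zeros in the star, then the conjugacy and the new field are $C^\infty$.} The field lines may be knotted, linked or chaotic, and the zero set is unrestricted. This is an existence theorem. We do not claim that the equilibria are stable, or that relaxation reaches them.

The mechanism is that a field can be corrugated in a vertical plane if heavier gas rests in the dips, as in the prominence model of Kippenhahn and Schl\"uter \cite{KS}. Fine corrugations exert a mean stress, and together with the pressure these stresses span all symmetric tensors. We use them to cancel the Maxwell stress of the given field. Two facts have to be proved:
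\begin{itemize}
\item[(i)] a small stress can be produced \emph{exactly}, by a \emph{smooth} deformation;
\item[(ii)] a large stress can be produced up to an arbitrarily small error, with upper and lower bounds on the field that do not depend on the error.
\end{itemize}

Cancelling a stress by oscillations is the method of Nash \cite{Na} and of De Lellis and Sz\'ekelyhidi \cite{DS}. Generating the oscillations by diffeomorphisms, so as to keep the topology, is the idea of \cite{EPP}. Such schemes normally give rough solutions. With gravity, however, the symbol of the linearized equation is onto \emph{and} has a kernel that carries stress, at every wave vector not orthogonal to the field or parallel to gravity. Oscillatory errors can therefore be removed to any order by a parametrix (cf.\ \cite{IO}). The remaining errors can be absorbed to any order in the amplitudes, in the spirit of K\"all\'en \cite{Ka}. Letting the order grow along the iteration gives (i). For (ii) we use corrugations that are almost one-sided.

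In \S2 we reduce \eqref{static} to an equation for a stress. In \S3 we state a local theorem on stresses and the main theorem, which are proved in \S4 and \S5. Appendix A treats smooth flux tubes and uniform gravity. Appendix B shows that the main theorem is false for isentropic stars.

\section{Formulation of the Problem}

We fix a non-magnetic spherical star occupying $\St=\{|x|<r_*\}$. By this we mean continuous radial functions $\rho_0,p_0$, smooth and positive in $\St$ and zero outside, such that
\[
\nabla p_0=-\rho_0\nabla\Phi_0,\qquad \Phi_0=-\rho_0*|x|^{-1}.
\]
Note that $\nabla\Phi_0$ vanishes only at the origin. The star is \emph{stably stratified} if its entropy satisfies $\nabla s_0\cdot\nabla\Phi_0>0$ in $\St\setminus\{0\}$. The Lane--Emden stars $p_0=\rho_0^{\gamma_0}$, $\gamma_0>6/5$, are examples, and they are stably stratified when $\gamma_0<\gamma$.

A field $B\in C^\infty\cap L^2(\RR^3)$ is \emph{admissible} if $\dv B=0$ and $\curl B$ has compact support in $\St$. Thus $B$ is the Biot--Savart field of an arbitrary smooth divergence-free current compactly supported in the star. All its derivatives are bounded.

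Let $\phi$ be a volume-preserving homeomorphism of $\RR^3$ which restricts to a smooth diffeomorphism of $\{B\ne0\}$ onto its image. We set $\phi_*B=(B\cdot\nabla\phi)\circ\phi^{-1}$ on that image, and $\phi_*B=0$ elsewhere. If $\phi_*B$ is Lipschitz, then $\phi$ conjugates the flows of $B$ and $\phi_*B$.

Write $u\odot v=u\otimes v+v\otimes u$ and $T(v)=v\otimes v-\frac12|v|^2I$. Since $\dv T(v)=(\curl v)\times v+(\dv v)v$, the force balance in \eqref{static} reads
\begin{equation}\label{cons}
\dv\big(T(\BB)-T(\nabla\Phi)\big)=4\pi\nabla p .
\end{equation}
Given an admissible $B$ and $\eps>0$, put $\kappa=\eps^2$ and $g=\nabla\Phi_0$. Our unknowns are a map $\phi$ as above and two functions $\psi,P$, with $\phi-\id$, $\psi$, $P$ compactly supported in $\St$. With $B'=\phi_*B$ we set
\begin{equation}\label{ansatz}
\begin{gathered}
\BB=\eps B',\qquad \Phi=\Phi_0+\kappa\psi,\qquad \rho=\rho_0+\frac{\kappa}{4\pi}\Delta\psi,\\
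p=p_0+\frac{\kappa}{4\pi}\Big(\frac{|B|^2-|B'|^2}{2}+g\cdot\nabla\psi+\frac\kappa2|\nabla\psi|^2-P\Big).
\end{gathered}
\end{equation}
Because $\psi$ has compact support, $\Phi=-\rho*|x|^{-1}$ and $\int\rho=\int\rho_0$. Define
\begin{equation}\label{stress}
\Sigma=B'\otimes B'-B\otimes B-g\odot\nabla\psi-\kappa\nabla\psi\otimes\nabla\psi+PI .
\end{equation}
Then $T(\BB)-T(\nabla\Phi)+T(\nabla\Phi_0)-4\pi(p-p_0)I=\kappa(T(B)+\Sigma)$. So \eqref{cons} is equivalent to
\begin{equation}\label{goal}
\dv\Sigma=-\dv T(B).
\end{equation}

\section{Formulation in Terms of Stresses}

We shall solve \eqref{goal} with a general right-hand side. Fix $\kappa\in[0,1]$ and an open set $\Omega\subset\RR^3$. A \emph{state} is a pair $(B,g)$ of smooth vector fields on $\Omega$ with $\dv B=0$. It is a \emph{$K$-state} if $|B|$ and $|g|$ take values in $[K^{-1},K]$. A \emph{stress} is a smooth field of symmetric matrices.

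A \emph{deformation} is a triple $(\phi,\psi,P)$, where $\phi$ is a smooth volume-preserving diffeomorphism of $\Omega$ and $\psi,P$ are smooth functions. Its support is that of $(\phi-\id,\psi,P)$. It takes $(B,g)$ to the new state
\[
(B',g')=(\phi_*B,\ g+\kappa\nabla\psi).
\]
It \emph{realizes} the stress $R$ if the tensor \eqref{stress} satisfies $\dv\Sigma=\dv R$.

Stresses add under composition. Suppose that $(\phi_1,\psi_1,P_1)$ realizes $R_1$ from $(B,g)$, and that $(\phi_2,\psi_2,P_2)$ realizes $R_2$ from the resulting state. Then, by \eqref{stress}, $(\phi_2\circ\phi_1,\psi_1+\psi_2,P_1+P_2)$ realizes $R_1+R_2$ from $(B,g)$.

Let $\MM=(M_0,M_1,\dots)$ be a sequence of constants. A function or tensor $f$ is \emph{bounded by} $\MM$ if $|\nabla^jf|\le M_j$ for all $j$. For a deformation we require this of $\phi^{\pm1}-\id$, $\psi$ and $P$. For a state we require it of $B$ and $g$, and we also require an $M_0$-state. We write $D_a=\{|x|<a\}$.

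\begin{thm}\label{local}
For every $\MM$ there are $\kappa_1>0$ and $\MM'$ with the following property. Let a state on $D_2$ and a stress $R$ supported in $D_1$ be bounded by $\MM$, and let $0\le\kappa\le\kappa_1$. Then $R$ is realized by a deformation supported in $D_{3/2}$. The deformation and the new state are bounded by $\MM'$.
\end{thm}

Our main result follows from this.

\begin{thm}\label{main}
Let $(\rho_0,p_0,\Phi_0)$ be a non-magnetic spherical star, let $B_0$ be any admissible field, and let $\eta>0$. There are a compact set $\cK\subset\St$ and constants $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$, the system \eqref{static} has a solution with the following properties.

\smallskip\noindent
{\rm(1)} $\BB=\eps\,\phi_*B_0$. Here $\phi$ is a volume-preserving bi-Lipschitz homeomorphism of $\RR^3$, equal to the identity outside $\cK$, which is a $C^\infty$ diffeomorphism from $\{B_0\neq0\}$ onto $\{\BB\ne0\}$. Moreover,
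\[
\sup|\phi-\id|+\|\phi_*B_0-B_0\|_{H^{-1}}<\eta .
\]

\noindent
{\rm(2)} $(\rho,p,\Phi)=(\rho_0,p_0,\Phi_0)$ outside $\cK$. The density and pressure are positive in $\St$, and $\int\rho=\int\rho_0$. Also $\|\BB\|_{W^{1,\infty}}\le C\eps$ and
\[
\|\rho-\rho_0\|_{W^{1,\infty}}+\|p-p_0\|_{W^{2,\infty}}+\|\Phi-\Phi_0\|_{W^{3,\infty}}\le C\eps^2 .
\]

\noindent
{\rm(3)} $\BB$, $\rho-\rho_0$, $p-p_0$ and $\Phi-\Phi_0$ are $C^\infty$ on $\{\BB\ne0\}$. If $B_0$ has no zeros in $\St$, then they and $\phi^{\pm1}$ are $C^\infty$ on $\RR^3$.

\smallskip\noindent
{\rm(4)} If the non-magnetic star is stably stratified, then $\nabla s\cdot\nabla\Phi>0$ almost everywhere in $\St$.
\end{thm}

\begin{rem}
The Lorentz force, extended by zero to $\{\BB=0\}$, is continuous, and the force balance holds at every point. The surface of the star is exactly a sphere, and its exterior gravitational field is exactly that of a point mass. Its exterior magnetic field is the prescribed vacuum field $\eps B_0$.
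\end{rem}

\begin{rem}
Some bound on $\eps$ is needed in general, since by the virial theorem the magnetic energy cannot exceed the magnitude of the gravitational energy \cite{CF}. We make no attempt to estimate $\eps_0$.
\end{rem}

\section{Proof of Theorem \ref{local}}

For $\lambda>0$ let $\|f\|_{j,\lambda}=\max_{0\le i\le j}\lambda^{-i}\sup|\nabla^if|$. We write $f=O_\lambda(t)$ if $\|f\|_{j,\lambda}\le C_jt$ for every $j$. The constants may depend on the bounds for the data and on parameters declared to be fixed. They never depend on $\kappa$, on the amplitudes $t,\delta$, or on the frequency $\nu\ge1$.

\subsection{Waves}
For a symmetric tensor $A$ and a vector $k\neq0$ put
\[
(\cC A)_{ij}=\epsilon_{iab}\epsilon_{jcd}\partial_a\partial_cA_{bd},\qquad
(\cC_kA)_{ij}=\epsilon_{iab}\epsilon_{jcd}k_ak_cA_{bd}.
\]
The tensor $\cC A$ is symmetric and divergence-free. Also $(\cC_kA)k=0$, and
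\begin{equation}\label{beltrami}
S=\cC_k\big(|k|^{-4}\cC_kS\big)\qquad\text{if $S$ is symmetric and }Sk=0 .
\end{equation}

Let $X=(V,\psi,P,A)$ consist of a vector field, two functions and a symmetric tensor. Set $\xi=\curl V$ and $b=\curl(\xi\times B)=B\cdot\nabla\xi-\xi\cdot\nabla B$. If $X$ is real and compactly supported, it generates the deformation $(\phi,\psi,P)$, where $\phi$ is the time-one map of $\xi$. The parts of $\Sigma+\cC A$ that are linear and quadratic in $X$ are
\begin{align*}
\cL X&=B\odot b-g\odot\nabla\psi+PI+\cC A,\\
\cQ X&=b\otimes b+\tfrac12B\odot\curl(\xi\times b)-\kappa\nabla\psi\otimes\nabla\psi .
\end{align*}

The \emph{wave} with amplitude $u=(V,\psi,P,A)$ and wave vector $k$ is
\[
[u]_k=e^{i\nu k\cdot x}\big((i\nu)^{-2}V,\ (i\nu)^{-1}\psi,\ P,\ (i\nu)^{-2}A\big).
\]
We have $\cL[u]_k=e^{i\nu k\cdot x}(L_0+\nu^{-1}L_1+\nu^{-2}L_2)u$. Here $L_1,L_2$ are differential operators independent of $\nu$, and
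\[
L_0u=(B\cdot k)\,B\odot(k\times V)-\psi\,g\odot k+PI+\cC_kA .
\]
In particular,
\begin{equation}\label{symbol}
(L_0u)k=(B\cdot k)^2\,k\times V-\psi\big(|k|^2g+(g\cdot k)k\big)+Pk .
\end{equation}

Suppose that $B\cdot k\ne0$. With $\psi=0$ we can choose $V\perp k$ and $P$ to give \eqref{symbol} any value, and then choose $A$ by \eqref{beltrami}. So $L_0$ has a right inverse $J$ which depends smoothly on $B$. Next let
\[
w_k=g-\frac{g\cdot k}{|k|^2}k,\qquad V_k=-\frac{k\times w_k}{|k|^2\,B\cdot k},\qquad \psi_k=\frac{B\cdot k}{|k|^2},\qquad P_k=2\psi_k\,g\cdot k .
\]
Then $(B\cdot k)\,k\times V_k=w_k$, and \eqref{symbol} vanishes. Formula \eqref{beltrami} provides $A_k$ such that $u_k=(V_k,\psi_k,P_k,A_k)$ satisfies $L_0u_k=0$. We put
\[
W_k=w_k\otimes w_k-\kappa\,(B\cdot k)^2|k|^{-4}\,k\otimes k .
\]
Both $w_k$ and $W_k$ depend on $k$ only through the line $\RR k$.

\begin{lem}\label{waves}
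Fix $k\neq0$, $c>0$ and an integer $N\ge1$. Let the state be bounded by $\MM$, and let $|B\cdot k|\ge c$ on a compact set $E\subset\Omega$.

{\rm(a)} If $S=O_1(t)$ is a complex symmetric tensor supported in $E$, there is $u=O_1(t)$ supported in $E$ with $\cL[u]_k=e^{i\nu k\cdot x}\big(S+O_1(t\nu^{-N})\big)$.

{\rm(b)} If $a=O_1(t)$ is a real function supported in $E$, there is $u=O_1(t)$ supported in $E$ such that $X=\sqrt2\,\mathrm{Re}\,[u]_k$ satisfies
\[
\cL X=O_\nu(t\nu^{-N}),\qquad \langle\cQ X\rangle=a^2W_k+O_1(t^2/\nu).
\]
Here $\langle\cdot\rangle$ denotes the terms without a factor $e^{\pm2i\nu k\cdot x}$.
\end{lem}

\begin{proof}
Let $L'=\nu^{-1}L_1+\nu^{-2}L_2$. For (a), take $u=J\sum_{n=0}^{N-1}(-L'J)^nS$. For (b), add to $au_k$ the amplitude given by (a) for $S=-L'(au_k)=O_1(t/\nu)$. Up to $O_1(t/\nu)$, the amplitudes of $b$ and $\nabla\psi$ are then $aw_k$ and $a\psi_kk$, which gives the term $a^2W_k$. The amplitude of $\xi$ is $O_1(t/\nu)$, so $\langle\curl(\xi\times b)\rangle=\curl\langle\xi\times b\rangle=O_1(t^2/\nu)$.
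\end{proof}

\begin{lem}\label{geom}
For each $K\ge1$ there are $\kappa_0,c\in(0,1)$, unit vectors $e_1,\dots,e_n$, and smooth functions $\Gamma_l(B,g,\kappa,S)\ge0$ with the following property. If $|B|,|g|\in[K^{-1},K]$, $0\le\kappa\le\kappa_0$, and $S$ is symmetric with $|S|\le c$, then
\[
\sum_l\Gamma_l^2\,W_{e_l}=I+S,\qquad\text{and}\qquad \Gamma_l=0\ \text{ when }|B\cdot e_l|<c .
\]
\end{lem}

\begin{proof}
Fix the vectors $B$ and $g$. Let $w$ be a unit vector neither parallel nor orthogonal to $g$, and let $e$ be the direction of $g-(g\cdot w)w$. Then $w_e=(g\cdot w)w$. So the lines $\RR w_e$ are dense among all lines, and this remains true if we require $B\cdot e\ne0$.

For the six vectors $w=(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$, the matrices $w\otimes w$ form a basis of the symmetric matrices in which $I$ has positive coordinates. This is an open condition. Hence we can find six unit vectors $e$ with $B\cdot e\ne0$ such that the matrices $w_e\otimes w_e$ have the same property. Near $(B,g,0,0)$, the coordinates of $I+S$ in the basis $W_e$ are then smooth and positive. Take their square roots, and patch with a finite quadratic partition of unity in the variables $(B,g)$.
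\end{proof}

\subsection{Small stresses}
The first step improves the error from $\delta$ to $\delta^{3/2}$, at a frequency which is an arbitrarily small power of $1/\delta$.

\begin{lem}\label{smoothstep}
Fix $N\ge1$. Let the state be bounded by $\MM$, and let $\kappa\le\kappa_0(M_0)$. Let $R=O_1(\delta)$, where $0<\delta\le1$, and suppose that the closed $1$-neighborhood of $\supp R$ is a compact subset of $\Omega$. Put $\nu=\delta^{-1/N}$. Then there are a stress $R'$ and a deformation realizing $R-R'$, both supported in that neighborhood, with
\[
\nu(\phi^{\pm1}-\id),\ \ \nu\psi,\ \ P,\ \ B'-B=O_\nu(\delta^{1/2}),\qquad R'=O_\nu(\delta^{3/2}).
\]
\end{lem}

\begin{proof}
We use Lemma \ref{geom} with $K=M_0$. Number the pairs $(q,l)$, $0\le q<N$, $1\le l\le n$, by $i=qn+l$. Put $k_i=L^ie_l$, where $L=2K/c$, and $t_q=\delta\nu^{-q}$.

We construct stresses $R_q=O_1(t_q)$ supported within distance $q/N$ of $\supp R$, beginning with $R_0=R$. Given $R_q$, choose a constant $C_q\geq 1$ with $|R_q|\le cC_qt_q$. Choose $\chi_q=O_1(1)$ equal to $1$ on $\supp R_q$ and supported within distance $(q+1)/N$ of $\supp R$. For $i=qn+l$ set
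\[
a_i=(C_qt_q)^{1/2}\chi_q\,\Gamma_l\big(B,g,\kappa,R_q/(C_qt_q)\big)=O_1(t_q^{1/2}).
\]
Then $\sum_la_i^2W_{k_i}=R_q+C_qt_q\chi_q^2I$. Let $X_i$ be given by Lemma \ref{waves}(b) for $a_i$ and $k_i$, with $E=\supp a_i$. Define
\[
R_{q+1}=R_q+C_qt_q\chi_q^2I-\sum_l\langle\cQ X_{qn+l}\rangle=O_1(t_{q+1}).
\]
This completes the induction. Summing over $q$ gives
\[
\sum_i\langle\cQ X_i\rangle=R+P_0I+O_1(\delta^2),\qquad P_0=\sum_qC_qt_q\chi_q^2 .
\]

Let $X'=\sum X_i$. Since $\nu^{-N}=\delta$, we have $\cL X'=O_\nu(\delta^{3/2})$. The tensor $\cQ X'-\sum\langle\cQ X_i\rangle$ is a finite sum of terms $\mathrm{Re}(e^{i\nu k\cdot x}S)$. In each of them $k=2k_i$ or $k=k_i\pm k_j$ with $j<i$, and $S=O_1(\delta)$ is supported in $\supp a_i$. On that set,
\[
|B\cdot k|\ge cL^i-KL^{i-1}=cL^i/2 .
\]
By Lemma \ref{waves}(a), there is a real sum of waves $X''$, with amplitudes $O_1(\delta)$, such that $\cL X''$ cancels all these terms up to $O_\nu(\delta^2)$. Hence $X=X'+X''-(0,0,P_0,0)$ satisfies
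\[
\cL X+\cQ X=R+O_\nu(\delta^{3/2}).
\]

Take the deformation generated by $X$. In the variable $\nu x$ its velocity field is $\nu\xi$, which is $O(\delta^{1/2})$ with all derivatives. So its flow satisfies $\nu(\phi_t^{\pm1}-\id)=O_\nu(\delta^{1/2})$ for $0\le t\le1$. For a divergence-free field $Y$ we have $\frac{d}{dt}\phi_{t*}Y=\phi_{t*}\curl(\xi\times Y)$. Taylor's formula in $t$ therefore gives
\[
B'=B+b+\tfrac12\curl(\xi\times b)+O_\nu(\delta^{3/2}).
\]
Thus $R'=R-\Sigma-\cC A$ has the required properties.
\end{proof}

Next we remove the loss of derivatives by mollifying. Given a state, a stress $R$, and $\delta,\lambda>0$, put
\[
h_j=\max\Big\{\max_{1\le i\le j}\lambda^{-i}\sup|\nabla^i(B,g)|,\ \ \delta^{-1}\|R\|_{j,\lambda}\Big\},
\]
and $h_j^*=(1+h_j)(1+h_{\lfloor j/2\rfloor})$. We always assume that these numbers are finite, and that the closed $\lambda^{-1}$-neighborhood of $\supp R$ is a compact subset of $\Omega$.

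\begin{lem}\label{step}
Let $K\ge1$ and $m\ge18$. There is $\delta^{(m)}>0$, depending only on $K$ and $m$, with the following property. Suppose that $(B,g)$ is a $K$-state, $\kappa\le\kappa_0(2K)$, $\delta\le\delta^{(m)}$ and $h_m\le1$. Put $\Lambda=\lambda\delta^{-3/m}$. Then there are a stress $R'$ and a deformation realizing $R-R'$, both supported within distance $1/(4\lambda)$ of $\supp R$, such that for all $j$
\begin{gather*}
\|(\Lambda(\phi^{\pm1}-\id),\,\Lambda\psi,\,P)\|_{j,\Lambda}\le C\delta^{1/2},\\
\|(B'-B,\,g'-g)\|_{j,\Lambda}\le C\delta^{1/2}h_j^*,\qquad \|R'\|_{j,\Lambda}\le C\delta^{3/2}h_j^* .
\end{gather*}
Here $C=C(K,m,j)$.
\end{lem}

\begin{proof}
The problem is invariant under dilations, with $\psi$ scaling as a length. So we may take $\lambda=1$. Let $\ell=\delta^{2/m}$, which we may assume is less than $1/10$. Let $\bar B,\bar g,\bar R$ be the mollifications at scale $\ell$, by a kernel supported in $D_1$ whose moments of orders $1,\dots,m-1$ vanish. We work in the $\frac12$-neighborhood of $\supp R$. There $\dv\bar B=0$, $(\bar B,\bar g)=O_{1/\ell}(1)$ and $\bar R=O_{1/\ell}(\delta)$, with constants depending only on $K$ and $m$. Furthermore,
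\begin{equation}\label{moll}
\|(B-\bar B,\ g-\bar g,\ R-\bar R)\|_{j,1/\ell}\le C\ell^m(1+h_j)=C\delta^2(1+h_j).
\end{equation}
Indeed, derivatives of order $i\le m$ are at most $C\ell^{m-i}$, and those of order $i>m$ are at most $Ch_i$. In particular $(\bar B,\bar g)$ is a $2K$-state for small $\delta$.

Apply Lemma \ref{smoothstep} to the mollified data, with $N=m$ and with $\ell$ as the unit of length. The resulting frequency is $\ell^{-1}\delta^{-1/m}=\Lambda$. We obtain a deformation with the stated bounds and an error $\bar R'=O_\Lambda(\delta^{3/2})$, both supported within distance $2\ell$ of $\supp R$.

Let $\bar\Sigma$ and $\Sigma$ be the tensors \eqref{stress} of this deformation for $(\bar B,\bar g)$ and for $(B,g)$. Put
\[
R'=\bar R'+(R-\bar R)+(\bar\Sigma-\Sigma).
\]
Then $\dv\Sigma=\dv(R-R')$. The map $\phi_*$ is bounded in each norm $\|\cdot\|_{j,\Lambda}$. Every term of $\bar\Sigma-\Sigma$ is a product of two factors, one of which is $B-\bar B$, $\phi_*(B-\bar B)$ or $g-\bar g$. In Leibniz' rule one of the two factors receives at most $j/2$ derivatives. The remaining estimates now follow from \eqref{moll}.
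\end{proof}

We can now prove statement (i) of the introduction.

\begin{lem}\label{small}
For every $K\ge1$ there are $\delta_*(K),\kappa_*(K)>0$ with the following property. Let $(B,g)$ be a $K$-state, and suppose that $\kappa\le\kappa_*$, $\delta\le\delta_*$, $\lambda\ge1$ and $h_{18}\le1$. Then $R$ is realized by a deformation supported within distance $1/\lambda$ of $\supp R$, with
\[
|B'-B|+|g'-g|\le2\delta^{1/3}\le 1/(2K).
\]
If the data are bounded by $\MM$, the deformation has bounds depending only on $K,\delta,\lambda,\MM$.
\end{lem}

\begin{proof}
We use Lemma \ref{step} for $2K$-states, so $\kappa_*=\kappa_0(4K)$. After one step, let $h_j'$ be computed from $(B',g',R')$ with the parameters $(\delta^{4/3},\Lambda)$. Since $3/m\le1/6$,
\begin{equation}\label{hrec}
h_j'\le\frac\lambda\Lambda h_j+C\delta^{1/6}h_j^*\le C\delta^{3/m}h_j^* .
\end{equation}
For $j\le m+1$ we have $h_j^*\le2(1+h_j)$. After decreasing $\delta^{(m)}$, we may therefore assume that $\Lambda\ge2\lambda$ and
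\begin{gather}
h_j'\le\tfrac14(1+h_j)\qquad(j\le m+1),\label{contract}\\
|B'-B|+|g'-g|\le\delta^{1/3},\qquad \|(\phi-\id,\psi,P)\|_{m,\Lambda}\le\delta^{1/3}.\label{incr}
\end{gather}

Starting from $(\delta_0,\lambda_0,m_0)=(\delta,\lambda,18)$, we apply the step repeatedly to the remaining stress $R_q$, with
\[
\delta_{q+1}=\delta_q^{4/3},\qquad \lambda_{q+1}=\lambda_q\delta_q^{-3/m_q}.
\]
For small $\delta_*$ we have $\sum\delta_q^{1/3}\le2\delta^{1/3}\le1/(2K)$, so all the states are $2K$-states. The closed $\lambda_q^{-1}$-neighborhoods of $\supp R_q$ are nested.

The integers $m_q$ are chosen as follows. As long as $m$ is held fixed, \eqref{contract} preserves the condition $h_m\le1$. After finitely many steps it also gives $h_{m+1}\le1$, and $\delta_q\le\delta^{(m+1)}$ eventually holds too. We then raise $m$ by one, having made at least one step with each value. By \eqref{hrec}, at every stage all the $h_j$ have bounds depending only on $K,\delta,\lambda,\MM$. So the whole sequence $m_q\to\infty$ can be chosen in terms of these quantities.

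Now $\log(1/\delta_q)=(4/3)^q\log(1/\delta)$ and $m_q\to\infty$. Therefore
\[
\log\lambda_{q+1}=\log\lambda+\sum_{i\le q}\frac3{m_i}\log\frac1{\delta_i}=o\Big(\log\frac1{\delta_q}\Big).
\]
It follows that $\sum_q\delta_q^{1/3}\lambda_{q+1}^j<\infty$ for every $j$. By \eqref{incr}, the increments $(\phi_q-\id,\psi_q,P_q)$ are summable in every $C^j$; the finitely many with $m_q<j$ are bounded by Lemma \ref{step}. By the chain rule and induction on $j$, the maps $\phi_q\circ\dots\circ\phi_0-\id$ are bounded, and then Cauchy, in every $C^j$. The limit map has Jacobian $1$ and is the identity outside a compact set. It is thus a diffeomorphism, and Cramer's rule bounds the derivatives of its inverse. Since $R_q\to0$ uniformly, the limiting deformation realizes $R$.
\end{proof}

\subsection{Large stresses}
In the next two lemmas $\kappa=0$, so $g$ never changes. The state is defined on $D_2$, the function $a$ is supported in $D_{5/4}$, and both are bounded by $\MM$. A \emph{profile} is a smooth $2\pi$-periodic function with mean $0$ and mean square $1$.

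\begin{lem}\label{corr}
Let $f$ be a profile and $\sigma>0$. Suppose that $1\le|k|\le2$ and that $|B\cdot k|\ge c>0$ on $\supp a$. Then $a^2w_k\otimes w_k$ is realized by a deformation supported in $D_{4/3}$ such that, for some $\nu$,
\[
|B'-B-a\,f(\nu k\cdot x)\,w_k|\le\sigma .
\]
Its bounds depend only on $\MM,c,f,\sigma$.
\end{lem}

\begin{proof}
Choose periodic $F,G$ with $F''=f$ and $G''=f^2-1$. Evaluating these functions at $\nu k\cdot x$, set
\begin{gather*}
V=\nu^{-2}FaV_k,\qquad \psi=\nu^{-1}F'a\psi_k,\qquad P=faP_k,\\
A=\nu^{-2}\big(FaA_k-Ga^2|k|^{-4}\cC_k(w_k\otimes w_k)\big),
\end{gather*}
and take the deformation they generate.

Fix $x_0\in\supp a$. Put $y=\nu(x-x_0)$, $\vartheta=\nu k\cdot x_0$, and let $v$ be the value of $aw_k/(B\cdot k)$ at $x_0$. On bounded sets of $y$, the velocity field $\nu\xi$ equals $F'(k\cdot y+\vartheta)v$ up to $O(1/\nu)$ in every $C^j$. Since $v\perp k$, the time-one map of the latter field is the shear $y\mapsto y+F'(k\cdot y+\vartheta)v$. This shear preserves $k\cdot y$, and it pushes the constant field $B(x_0)$ to $B(x_0)+f(k\cdot y+\vartheta)(aw_k)(x_0)$. All estimates are uniform in $x_0$, so
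\[
B'=B+afw_k+O_\nu(1/\nu).
\]
Consequently, by \eqref{beltrami},
\begin{align*}
\Sigma+\cC A&=af\,L_0u_k+a^2f^2\,w_k\otimes w_k-a^2(f^2-1)\,w_k\otimes w_k+O_\nu(1/\nu)\\
&=a^2w_k\otimes w_k+O_\nu(1/\nu).
\end{align*}
The error is supported in $\supp a$.

For large $\nu$ we have $|B'\cdot k|\ge c/2$ on $\supp a$, and $B'=B$ elsewhere. So $(B',g)$ is a $K$-state with $K$ independent of $\nu$. For large $\nu$, Lemma \ref{small} applies to the error with $\lambda=C\nu$ and $\delta=C/\nu$. It removes the error and changes the field by $O(\nu^{-1/3})$.
\end{proof}

We cannot expect $B\cdot k\ne0$ on all of $\supp a$, especially after earlier corrugations. The next lemma removes this condition and gives statement (ii).

\begin{lem}\label{rankone}
For every $K\ge1$ there is $K'$, depending only on $K$, with the following property. Let $(B,g)$ be a $K$-state, and let $0\le a\le K$, $|e|=1$ and $0<\tau<1/2$. Then there is a deformation supported in $D_{4/3}$ which produces a $K'$-state and realizes a stress $S$ with
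\[
\supp S\subset\supp a,\qquad |S-a^2w_e\otimes w_e|\le K'\tau .
\]
The deformation and $S$ have bounds depending only on $\MM,K,\tau$.
\end{lem}

\begin{proof}
Fix a profile $f\ge-\mu$, where $\mu=1/(64K^3)$. A tall narrow bump minus its mean provides one. Let $\sum\chi_i^2=1$, $\chi_i\geq0$, be a partition of unity subordinate to the open cubes of side $2d$ centered on $d\mathbb Z^3$. Each point lies in at most $8$ of the supports. Let $a_i=\chi_ia$, discard those that vanish identically, and choose $x_i\in\supp a_i$. Put $n_i=B(x_i)/|B(x_i)|$ and
\begin{align*}
k_i&=\pm e+\tau n_i,&&\text{with the sign for which }\pm e\cdot n_i\ge0,\\
f_i&=\pm f,&&\text{with the sign for which }\pm w_{k_i}(x_i)\cdot n_i\ge0 .
\end{align*}
Then $1\le|k_i|\le2$. For arbitrary $\nu_i$ let $b_i=a_if_i(\nu_ik_i\cdot x)w_{k_i}$. Below, $o(1)$ denotes a quantity which tends to $0$ with $d$, at a rate depending only on $\MM$ and $K$.

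Consider a point of $\supp a_j$. There
\[
B\cdot n_j\ge1/K-o(1),\qquad B\cdot k_j\ge\tau/K-o(1).
\]
If the point also lies in $\supp a_i$, then $n_i=n_j+o(1)$, and so $b_i\cdot n_j\ge-\mu K^2-o(1)$. In this case either $k_j=k_i+o(1)$ or $k_j=-k_i+2\tau n_j+o(1)$. Since $b_i\cdot k_i=0$, both alternatives give $b_i\cdot k_j\ge-2\tau\mu K^2-o(1)$.

We can therefore fix $d$ so that the following holds. If $B^*$ differs by at most $\tau/(16K)$ from $B$ plus any partial sum of the $b_i$, then
\begin{equation}\label{cone}
B^*\cdot k_j\ge\frac{\tau}{2K},\qquad B^*\cdot n_j\ge\frac1{2K}\qquad\text{on }\supp a_j,\ \text{for every }j.
\end{equation}

Apply Lemma \ref{corr} to the triples $(a_i,k_i,f_i)$ one after another, with errors $\sigma$ whose sum is at most $\tau/(16K)$. The first inequality in \eqref{cone} permits each application. By the second, the final field satisfies
\[
\frac1{2K}\le|B'|\le K+8K^2\max|f|+1 ;
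\]
outside the sets $\supp a_j$ this is clear. The stress realized is $S=\sum a_i^2\,w_{k_i}\otimes w_{k_i}$, and $|w_{k_i}-w_e|\le CK\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Every parameter below is chosen in terms of $\MM$ only. First let $\kappa=0$, and use Lemma \ref{geom} with $K=M_0$. Take $\chi\ge0$ equal to $1$ on $D_1$ and supported in $D_{5/4}$. With $t=M_0/c$, put $a_l=t^{1/2}\chi\,\Gamma_l(B,g,0,R/t)$. Then
\[
\sum_la_l^2\,w_{e_l}\otimes w_{e_l}=R+t\chi^2I .
\]
Apply Lemma \ref{rankone} successively to $(a_1,e_1),\dots,(a_n,e_n)$, and subtract $t\chi^2$ from $P$. This realizes $R-R'$, where $R'$ is supported in $D_{5/4}$ and $|R'|\le C\tau$. It produces a $K''$-state. The constants $C$ and $K''$ are \emph{independent of $\tau$}, so we can fix $\tau$ with $C\tau\le\delta_*(K'')$. With $\delta=\delta_*(K'')$ and $\lambda$ large we then have $h_{18}\le1$, and Lemma \ref{small} realizes $R'$. The composite deformation realizes $R$ and is supported in $D_{4/3}$.

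For $\kappa>0$, the same deformation realizes $R-\kappa\nabla\psi\otimes\nabla\psi$ and produces the state $(B',g+\kappa\nabla\psi)$. For small $\kappa$ this state has bounds independent of $\kappa$. Take the corresponding $\delta=\delta_*$, then $\lambda$ large, and then $\kappa_1$ small. Lemma \ref{small} realizes the remaining stress $\kappa\nabla\psi\otimes\nabla\psi$ inside $D_{3/2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Near a zero of the field we apply Theorem \ref{local} on smaller and smaller balls.

\begin{lem}\label{whitney}
Let $(B,g)$ be a state on $\Omega$ with $g\neq0$ everywhere, and let $E\subset\Omega$ be compact. Let $\omega\ge0$ be a Lipschitz function on $\RR^3$, and suppose that $B\ne0$ on $U=\Omega\cap\{\omega>0\}$. Let $R$ be a stress on $U$ which vanishes outside $E$. Assume that on $U$
\begin{equation}\label{weights}
|\nabla^jB|\le C_j|B|\,\omega^{-j},\qquad |\nabla^jR|\le C_j|B|^2\omega^{-j}\qquad(j\ge0).
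\end{equation}
Then there are $\theta_0,\kappa_2>0$ such that, for $0<\theta\le\theta_0$ and $0\le\kappa\le\kappa_2$, the stress $R$ is realized by a deformation of $U$. This deformation is trivial outside a fixed compact subset of $\Omega$. With $\varrho=\theta\omega$ it satisfies
\begin{equation}\label{out}
\begin{aligned}
|\nabla^j(\phi^{\pm1}-\id)|&\le C_j'\varrho^{1-j},&\qquad |\nabla^jB'|&\le C_j'|B|\varrho^{-j},\\
|\nabla^j\psi|&\le C_j'|B|^2\varrho^{1-j},& |\nabla^jP|&\le C_j'|B|^2\varrho^{-j}.
\end{aligned}
\end{equation}
Extended by the identity, $\phi$ is a volume-preserving bi-Lipschitz map of $\RR^3$. All constants are independent of $\theta$ and $\kappa$.
\end{lem}

\begin{proof}
Take $\theta_0\le1$ so small that $\varrho$ is $\frac1{100}$-Lipschitz and $4\varrho<\mathrm{dist}(E,\partial\Omega)$ on $E$. Choose a maximal family of points $x_\alpha\in E\cap U$ for which the balls of radius $\varrho_\alpha/10$ are disjoint, where $\varrho_\alpha=\varrho(x_\alpha)$. The balls of radius $\varrho_\alpha/2$ then cover $E\cap U$.

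On the ball $\mathcal B_\alpha$ of radius $2\varrho_\alpha$, the function $\varrho$ is comparable to $\varrho_\alpha$. Hence $\mathcal B_\alpha\subset U$, and by \eqref{weights} $|B|$ is comparable there to $\beta_\alpha=|B(x_\alpha)|$. A volume count shows that the $\mathcal B_\alpha$ are locally finite in $U$ and that each meets a bounded number of others. So they split into a bounded number of classes of disjoint balls. A standard partition of unity gives $R=\sum\chi_\alpha R$, with $\chi_\alpha$ supported in the ball of radius $\varrho_\alpha$ and $|\nabla^j\chi_\alpha|\le C_j\varrho_\alpha^{-j}$.

On $\mathcal B_\alpha$ use the variable $(x-x_\alpha)/\varrho_\alpha$, and replace
\[
(B,\ g,\ R,\ \psi,\ P,\ \kappa)\quad\text{by}\quad
\Big(\frac B{\beta_\alpha},\ g,\ \frac R{\beta_\alpha^2},\ \frac{\psi}{\beta_\alpha^2\varrho_\alpha},\ \frac P{\beta_\alpha^2},\ \kappa\beta_\alpha^2\Big).
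\]
This preserves the equation $\dv\Sigma=\dv R$. The rescaled state and the rescaled $\chi_\alpha R$ are bounded by one sequence $\MM$, independent of $\alpha$ and $\theta$. The $\beta_\alpha$ are bounded above. So for small $\kappa$, Theorem \ref{local} realizes the stresses $\chi_\alpha R$ of the first class simultaneously.

By the last assertion of that theorem, the new state, rescaled on any $\mathcal B_\alpha$, is again bounded by one sequence. We may thus treat the second class, and so on. After boundedly many rounds we have realized $R$, with the estimates \eqref{out}. The map used in one round is the identity outside a union of disjoint balls. In each ball it is a compactly supported diffeomorphism, with uniform bounds on its derivative and that of its inverse. Such a map is bi-Lipschitz on $\RR^3$ and preserves volume.
\end{proof}

Gravity vanishes at the center of the star, so we first make the field constant there.

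\begin{lem}\label{center}
There is a smooth volume-preserving diffeomorphism $\phi_0$, supported in an arbitrarily small ball about $0$, such that $\phi_{0*}B_0$ is constant near $0$. Moreover, $|\nabla\phi_0|$ is bounded by an absolute constant.
\end{lem}

\begin{proof}
If $B_0$ vanishes near $0$, take $\phi_0=\id$. Otherwise there are points $x_0\neq0$ arbitrarily close to $0$ with $B_0(x_0)\ne0$. Let $\zeta$ be a cutoff equal to $1$ on $D_2$. The time-one map of $\frac12\curl\big(\zeta(x/|x_0|)\,x\times x_0\big)$ moves $x_0$ to $0$, and its derivative has an absolute bound. So we may assume that $B_0(0)\ne0$.

The volume-preserving flow box theorem gives a volume-preserving germ $\Psi=\id+O(|x|^2)$ with $\Psi_*B_0=B_0(0)$. The isotopy $\Psi(tx)/t$ from $\id$ to $\Psi$ is generated by divergence-free fields of size $O(|x|^2)$. These can be written as $\curl Y_t$, with $Y_t$ smooth and $O(|x|^3)$. For small $d$, the time-one map of $\curl(\zeta(x/d)Y_t)$ equals $\Psi$ near $0$ and is $C^1$-close to the identity.
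\end{proof}

Next we replace $-T(B)$ by a stress which vanishes near the center and near the surface. We use a classical fact \cite{Gu}. A smooth divergence-free stress $T$ on a ball or a spherical shell has the form $\cC A$, with $A$ smooth and symmetric, provided the fluxes of $T$ and $x\times T$ through the concentric spheres vanish. (This follows by applying de Rham's theorem to the rows of $T$ and of $x\times T$.)

\begin{lem}\label{initial}
Let $B$ be admissible and constant near $0$. Then there is a stress $R$ on $\{B\ne0\}$, vanishing outside a compact subset of $\St\setminus\{0\}$, with
\[
\dv R=-\dv T(B),\qquad |\nabla^jR|\le C_j|B|^{2-j}\quad(j\geq0).
\]
\end{lem}

\begin{proof}
The tensor $-T(B)$ itself satisfies these bounds. We shall take
\begin{equation}\label{Rdef}
R=-T(B)+\cC(\zeta A_0)+\cC(\chi A).
\end{equation}
Here $\cC A_0=T(B(0))$, with $A_0=0$ if $B(0)=0$. The cutoff $\zeta$ equals $1$ near $0$ and is supported where $B$ is constant. Then $R=0$ near $0$.

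Let $\curl B$ be supported in $D_{r_0}$, where $r_0<r_*$. If $B=0$ for $|x|>r_0$, we omit the last term of \eqref{Rdef} and are done. Otherwise $B$ is, in that region, the gradient of a non-constant harmonic function $H$. Since $B\in L^2$, we have $B=O(|x|^{-2})$. So $T(B)$ is divergence-free for $|x|>r_0$, and both fluxes vanish. Hence $T(B)=\cC A$ for $r_0<|x|<r_*$. It remains to cut off $A$ in a way that respects the zeros of $B$.

The zero set of $B$ in this shell is analytic. It has dimension at most one, by uniqueness in the Cauchy problem for $\Delta$. By Sard's theorem, we can choose $r_1\in(r_0,r_*)$ so that the sphere $|x|=r_1$ contains only finitely many zeros $z$, each with the following property. Near $z$ the zero set is an arc transverse to the sphere, along which $B$ vanishes to a constant finite order $n=n(z)\ge1$.

The derivatives of $H$ of order $n$ vanish along this arc. So the Taylor term of $H$ of degree $n+1$ at $z$ is constant in the direction of the arc. It is therefore a nonzero homogeneous harmonic polynomial in the two transverse variables, and its gradient vanishes only on the tangent line of the arc. It follows that
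\begin{equation}\label{lower}
|B(x)|\ge c|x-z|^n
\end{equation}
near $z$, in a conical neighborhood of the tangent plane of the sphere.

Since $T(B)=O(|x-z|^{2n})$, the Taylor polynomial of $A$ of degree $2n+1$ at $z$ is annihilated by $\cC$. By Saint-Venant's theorem it is the symmetrized gradient of a vector field. Cut this field off near $z$ and subtract its symmetrized gradient from $A$. This does not change $\cC A$, and now $A=O(|x-z|^{2n+2})$.

Let $d(x)$ be a bounded function, smooth and positive away from the points $z$, and equal to $|x-z|$ near each of them. Put
\[
\chi(x)=\chi_0\Big(\frac{|x|-r_1}{\tau d(x)}\Big),
\]
where $\chi_0$ is smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For small $\tau$, the layer $\big||x|-r_1\big|\le\tau d(x)$ is a compact subset of the shell. It contains no zeros other than the points $z$, and \eqref{lower} holds in it near each $z$. On the inner side of the layer the last term of \eqref{Rdef} vanishes. On the outer side $R=0$, and we extend $R$ by zero. In the layer, near $z$,
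\[
|\nabla^jR|\le C|x-z|^{2n-j}\le C|B|^2|x-z|^{-j}\le C|B|^{2-j},
\]
because $|B|\le C|x-z|$. In the rest of the layer $|B|$ is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B=\phi_{0*}B_0$ be given by Lemma \ref{center}. It is admissible, and we can make $\sup|\phi_0-\id|+\|B-B_0\|_{L^2}<\eta/2$. Take $R$ from Lemma \ref{initial}. Apply Lemma \ref{whitney} with
\[
\Omega=\St\setminus\{0\},\qquad g=\nabla\Phi_0,\qquad \omega=|B|,\qquad \kappa=\eps^2 .
\]
The first condition in \eqref{weights} holds because all derivatives of $B$ are bounded. Call the resulting deformation $(\phi_1,\psi,P)$, extend it trivially to $\RR^3$, and put $\phi=\phi_1\circ\phi_0$.

As $\theta\to0$, the maps $\phi_1$ tend uniformly to the identity with bounded Lipschitz constants, uniformly in $\kappa$. So $\nabla\phi_1\to I$ weak-$*$. For every test field $v$,
\[
\int\phi_{1*}B\cdot v=\int(B\cdot\nabla\phi_1)\cdot(v\circ\phi_1)\longrightarrow\int B\cdot v .
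\]
The difference $\phi_{1*}B-B$ is bounded and has support in a fixed compact set, so it tends to $0$ in $H^{-1}$. We fix $\theta$ so that the inequality in (1) holds for all small $\kappa$.

On $\{B\ne0\}$ the estimates \eqref{out} now read
\[
|\nabla^jB'|\le C_j|B|^{1-j},\qquad |\nabla^jP|\le C_j|B|^{2-j},\qquad |\nabla^j\psi|\le C_j|B|^{3-j}.
\]
Also, $|B|$ is at most a constant times the distance to $Z=\{B=0\}$. Hence $B'$, $\nabla P$ and $\nabla^2\psi$ are Lipschitz on $\RR^3$ and vanish on $Z$. The same is true of $\nabla|B'|^2$, $\nabla\Sigma$ and $\nabla T(B)$. All these bounds are uniform in $\kappa$.

The gradient of a Lipschitz function vanishes almost everywhere on its zero set, so $\dv B'=0$. Equation \eqref{goal} holds off $Z$ by construction, and on $Z$ both sides vanish. Therefore \eqref{ansatz} solves \eqref{static}, and (1)--(3) hold for small $\eps$.

Finally, $s-s_0$ and $\Phi-\Phi_0$ are $O(\eps^2)$ in $W^{1,\infty}$, and they are supported in a fixed compact subset of $\St\setminus\{0\}$. For a stably stratified star, $\nabla s_0\cdot\nabla\Phi_0$ has a positive lower bound on that set. This proves (4).
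\end{proof}

\section{Appendix}

\noindent{\bf Appendix A: Smooth Flux Tubes and Uniform Gravity.}
\smallskip

For confined fields that vanish in a regular way, the equilibrium is smooth across the zero set as well.

\begin{thmAone}
Let the admissible field $B_0$ have compact support in $\St$. Suppose there is a Lipschitz function $\omega\ge0$ with $\{\omega>0\}=\{B_0\ne0\}$ such that, on this set,
\[
|\nabla^jB_0|\le C_j|B_0|\,\omega^{-j},\qquad |B_0|\le C_j\,\omega^j\qquad(j\ge0).
\]
Then in Theorem \ref{main} one can take $\BB$, $\rho-\rho_0$, $p-p_0$ and $\Phi-\Phi_0$ in $C_c^\infty(\St)$.
\end{thmAone}

\begin{proof}
The last term of \eqref{Rdef} is absent, so \eqref{weights} holds with the weight $\omega\circ\phi_0^{-1}$. Use this weight in place of $|B|$ in the preceding proof. By \eqref{out}, all derivatives of $B'$, $\psi$ and $P$ vanish faster than any power of the distance to $Z$.
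\end{proof}

For example, take disjoint tubes around the components of any link in $\St$. On each tube use volume-preserving coordinates $(y,t)$, with $|y|<a$ and $t$ periodic. Put $d=a^2-|y|^2$ and
\[
B_0=e^{-1/d}\big(\partial_t+q(d)(y_1\partial_{y_2}-y_2\partial_{y_1})\big),
\]
where $q$ is any smooth function. The hypothesis holds with $\omega=d^2$ in the tubes and $\omega=0$ outside. So every link of flux tubes, with any twist, is carried by a star whose interior is smooth.

The method also applies to Parker's braided fields between two plates \cite{Pa}, once the gas has weight and its temperature is free. Here the field need not be weak. Let $\hat z=(0,0,1)$.

\begin{thmAtwo}
Let $B_0$ be a smooth divergence-free field without zeros in the slab $\Omega=\{0<x_3<1\}$, equal to $\hat z$ outside a compact subset of $\Omega$. Then there are a smooth volume-preserving diffeomorphism $\phi$, compactly supported in $\Omega$, and smooth positive functions $\rho,p$ such that $\BB=\phi_*B_0$ satisfies
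\[
\nabla p=-\rho\,\hat z+\frac1{4\pi}(\curl\BB)\times\BB .
\]
\end{thmAtwo}

\begin{proof}
Apply Lemma \ref{whitney} with $\omega=1$, $g=\hat z$, $\kappa=0$ and $R=\hat z\otimes\hat z-B_0\otimes B_0$. It gives $\dv(\BB\otimes\BB)=\Delta\psi\,\hat z+\nabla(\partial_3\psi-P)$. For a large constant $c$, take
\[
4\pi\rho=c+\Delta\psi,\qquad 4\pi p=c(2-x_3)+\partial_3\psi-P-\tfrac12|\BB|^2 .\qedhere
\]
\end{proof}

\medskip
\noindent{\bf Appendix B: Non-existence of Isentropic Stars with a Dense Field Line.}
\smallskip

In Theorem \ref{main} the entropy changes only by $O(\eps^2)$, but it cannot be kept constant. Suppose that \eqref{static} holds with $p=\rho^\gamma$, where $\rho$ is positive and locally Lipschitz in $\St$. Suppose also that $\BB$ is Lipschitz, has compact support in $\St$, and has a field line that is dense in its support. We claim that $\BB=0$.

The function $u=\frac{\gamma}{\gamma-1}\rho^{\gamma-1}+\Phi$ satisfies
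\[
4\pi\rho\nabla u=(\curl\BB)\times\BB\qquad\text{a.e. in }\St .
\]
So $\BB\cdot\nabla u=0$, and $u$ is invariant under the flow of $\BB$. Being continuous, $u$ is constant on $\supp\BB$. The Lorentz force therefore vanishes almost everywhere, that is, $\dv T(\BB)=0$. Multiplying by $x$ and integrating gives
\[
0=\int\mathrm{tr}\,T(\BB)=-\frac12\int|\BB|^2 ,
\]
as claimed.

Nonzero admissible fields with such a field line exist. Suspend a smooth ergodic area-preserving diffeomorphism of the closed disc \cite{Kat}. This gives a volume-preserving flow with a dense orbit on a solid torus, which we place in $\St$. Its flux $2$-form is closed, and its pullback to the boundary is zero. Pull the form back by a smooth self-map of the solid torus which is a diffeomorphism of the interior and which, near the boundary, replaces the normal coordinate $d$ by $e^{-1/d}$. The result is flat at the boundary, so it extends by zero to a smooth closed $2$-form on $\RR^3$. The corresponding field $B_0$ has a line dense in its support. Theorem \ref{main} gives a star with this topology, while no isentropic star of the same regularity has it.

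\end{document}
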